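# Sublogarithmic Offline Partial Sums in the Group Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing partial sums under a sequence of updates is a basic task in data structures, computational geometry and rank statistics. Standard methods spend $\Theta(\log n)$ additions per operation, which is optimal if the operations arrive online or if subtraction is forbidden. It has remained open whether this is also optimal in the offline group model, where the sequence is known in advance and subtraction is allowed. We show that it is not. Our procedure, batched dominance summation (BDS), handles any $n$ operations over any abelian group with $n\log n/(\log\log n)^{1-o(1)}$ additions and subtractions. It gains the same factor in each further dimension of orthogonal range searching, and it computes the weighted Kendall's tau of ranked data in $o(n\log n)$ time. On the bit-reversal sequence, the standard hard input for the online problem, it needs only $(\log n)^{3/4+o(1)}$ steps per operation. BDS groups small subproblems by type and solves all those of one type together, using a version of Alman's batch theorem for sparse matrices that needs no scalar multiplications.

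## I. Introduction

Dominance sums are the common core of several classical computations. Given points $p_1,\dots,p_n\in\mathbb R^d$ with weights $w_1,\dots,w_n$ in an abelian group, one asks for

$$
s_i=\sum_{j:\;p_j<p_i}w_j,\qquad i=1,\dots,n, \tag{1}
$$

where the inequality must hold in every coordinate. In the plane, the usual method [1], called the "binary procedure" below, has three steps: 1) split the points at the median of the first coordinate; 2) solve the two halves recursively; 3) pass the weights of the left half to the right half by a running sum along the second coordinate. It uses $O(n\log n)$ additions, and $O(n\log^{d-1}n)$ in dimension $d$.

A typical example is the partial-sums problem. An array receives updates, each adding a weight to one entry, and queries, each asking for the sum of a prefix. Represent every operation by the point (position, time) and give the queries weight zero. If the sequence is known in advance, answering the queries is a planar instance of (1).

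There are good reasons to expect the binary procedure to be optimal. Pătraşcu and Demaine [2] proved that partial sums need $\Omega(\log n)$ steps per operation online, even with subtraction. Hampapuram and Fredman [3] proved the same bound offline when subtraction is forbidden. For the offline problem with subtraction, however, the best lower bound is Chazelle's $\Omega(\log\log n)$ [4]. Pătraşcu and Demaine point out the exponential gap between this and the upper bound. The goal of this paper is to decide whether the logarithmic bound survives in this last model.

It does not. We introduce batched dominance summation (BDS), which computes (1) for every point set and every fixed $d\ge2$ with

$$
O\!\left(n\Big(\frac{\log n}{\log\log n}\Big)^{d-1}(\log\log\log n)^6\right) \tag{2}
$$

additions and subtractions. It uses no other operation on the weights. Given the ranks of the coordinates, (2) also bounds its total running time on a word RAM. For partial sums, the offline group model is therefore strictly stronger than both the online group model and the offline semigroup model. On the bit-reversal sequence, the saving is a power of $\log n$.

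### A. Related Work

For unit weights, Chan and Pătraşcu [5] compute planar dominance counts in $O(n\sqrt{\log n})$ time. Their gain comes from packing many short numbers into one machine word, so it does not extend to arbitrary weights. To our knowledge, no $o(n\log n)$ bound was known in the group model. In statistics, Knight [6] computes Kendall's tau by merge sort, and Wang et al. [7] give an $O(n\log n)$ version for its weighted form.

Our main tool comes from recent work on Fourier transforms of size $o(n\log n)$, which began with [8]. Alman [9] proved that over $\mathbb Q$, a matrix with at most $t$ nonzero entries in each row and column can be applied to a large batch of vectors at a cost of $\log^{O(1)}t$ per entry. We know this result through its statement and outline in Ye [10, Lemma 15.2]. Three devices in our proof are taken from that construction:

- a grid with isolated moves;
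- two conjugated subset-sum transforms that cancel outside the chosen positions;
- a convolution indexed by pairs of positions.

That statement allows multiplication by arbitrary rational constants, which a group does not provide. We therefore prove in full a version that uses only addition and subtraction. To avoid division we work with coprime moduli, following Cantor and Kaltofen [11]. Classifying small subproblems by type is the idea behind the Four Russians method [12].

Section II presents BDS, and Section III covers its implementation and parameters. Section IV compares it with earlier bounds. The formal results are in Section V, and Section VI lists what remains open. Proofs are given in the Appendix.

## II. Batched Dominance Summation

An *additive program* starts from its inputs and the constant $0$. Each step adds or subtracts two available values. For an integer matrix $M$, let $L(M)$ be the least number of steps needed to apply $M$ to a vector. Such a program is valid over every abelian group. The offline group complexity of (1) is $L(M)$ for the zero-one dominance matrix $M$ of the points.

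Both $L(AA')$ and $L(A\oplus A')$ are at most $L(A)+L(A')$. Deleting or permuting rows and columns does not increase $L$. Multiplying one value by an integer $c$ takes $O(\log(2+|c|))$ steps, by doubling.

Logarithms are to base two, and $[m]=\{1,\dots,m\}$. We assume that each coordinate takes the values $0,\dots,n-1$ once each. Ties are treated in Corollary 1.

### A. Computing Dominance Sums Locally

Fix an integer $k\ge1$ and put

$$
e=d-1,\qquad B=2^{ke},\qquad g=k^e,\qquad \ell=\lceil(\log n)/k\rceil .
$$

Write each of the first $e$ coordinates with $\ell$ digits in base $2^k$, most significant first. BDS makes one *pass* for each $\nu\in[\ell]^e$. In this pass:

- Two points belong to the same *list* if, for every $r\le e$, their $r$th coordinates share the first $\nu_r-1$ digits.
- Each list is sorted by the last coordinate.
- The *label* $c(i)$ of point $i$ is the vector whose $r$th component is digit $\nu_r$ of its $r$th coordinate. There are $B$ possible labels.

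We have $p_j<p_i$ exactly when, in some pass, $j$ precedes $i$ in a list and $c(j)<c(i)$ in every component. That pass is unique, since $\nu_r$ must be the first digit at which the $r$th coordinates differ. It suffices to sum these contributions in each pass.

Cut each list into *blocks* of $B$ consecutive points, the last block being possibly shorter. Contributions between different blocks are cheap. For each full block, tabulate the total weight of each label, take prefix sums along the $e$ axes of the table, and add the cumulative table of the preceding blocks. This takes $O(dB)$ additions. Each point then obtains the contribution of all earlier blocks from at most one table entry. The cost is $O(dn)$ per pass.

The contributions inside a block depend only on its *type* $\theta$, the sequence of its labels. They form a $D\times D$ matrix $M_\theta$, where $D\le B$ is the length of the block. We express $M_\theta$ through sparse matrices.

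For $\mu\in[k]^e$, group the points of the block according to the first $\mu_r-1$ bits of each label component $r$. Call a point *low* if bit $\mu_r$ of component $r$ is $0$ for every $r$, and *high* if it is $1$ for every $r$. Then $c(j)<c(i)$ exactly when, for some $\mu$, the two points share a group, $j$ is low and $i$ is high. Again $\mu$ is unique.

Cut each group, in list order, into *runs* of $g$ points, the last run being possibly shorter. There are $g$ values of $\mu$, so there are at most $D$ full runs in total. Now

$$
M_\theta=N_\theta+Q_\theta P_\theta S_\theta, \tag{3}
$$

where the four matrices are as follows.

- $N_\theta$ adds the weight of a low point to every later high point in the same run.
- $S_\theta$ sums the low points of each full run.
- $P_\theta$ takes prefix sums over the full runs of each group.
- $Q_\theta$ gives each high point the prefix sum ending at the preceding run, if there is one.

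Clearly $L(P_\theta)\le D$. The other three are zero-one matrices with at most $D$ rows and $D$ columns. Each of their rows and columns contains at most $g^2$ ones, because each $\mu$ contributes at most $g$.

### B. Evaluating Blocks in Batches

The binary procedure would spend $O(g)$ additions per point on a block, which gives back the old bound. The saving comes from treating many blocks of the same type together. For integers $\rho\ge2$ and $\sigma\ge1$, put

$$
t=2^{\rho\sigma},\qquad \Lambda=\rho^6\sigma^2 4^\sigma . \tag{4}
$$

If $t\ge2g^2$, Theorem 1 below provides a batch size $J=J(\rho,\sigma,D)$. Each sparse matrix in (3) can then be applied to $J$ vectors at a cost of $O(\Lambda)$ per entry. For $\sigma=1$, this cost is $O(\log^6t)$.

> **Algorithm 1: Batched Dominance Summation**
>
> For each pass $\nu\in[\ell]^e$:
>
> 1. Form the lists, labels and blocks.
> 2. Compute the contributions between blocks from the cumulative tables.
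> 3. Group the blocks by type. Pad each type that occurs with zero-weight blocks until its count is a multiple of $J$.
> 4. Evaluate (3) on $J$ blocks at a time, using Theorem 1 for $N_\theta$, $S_\theta$ and $Q_\theta$.
> 5. Add both contributions to the running totals $s_i$.

## III. Practical Considerations

The group model does not charge for work on indices. We explain here how that work is done within the same bound, and how the parameters are chosen.

### A. Implementation on a Word RAM

Consider a RAM with words of $\Omega(\log n)$ bits and unit-cost group operations, and use the parameters (5) below. Radix sort forms the lists of a pass in $O(dn)$ time. A type is described by $O(B\log B)=o(\log n)$ bits, so the blocks can be grouped by type in linear time.

The program for each possible type is written down once. Its construction in the Appendix is explicit and takes time polynomial in $JD$ and $t$, apart from the choice of selectors in Lemma 1. These can be found by exhaustive search in $2^{O(t\rho\log\rho+\rho^2)}=n^{o(1)}$ time. Both $J$ and the number of types are $n^{o(1)}$, so all preprocessing takes $n^{o(1)}$ time. Running a stored program takes constant time per step, input and output. Hence the algorithm is deterministic and its total time is (2).

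### B. Choices of Parameters

A larger $k$ means fewer passes, but also more types and larger batches. For arbitrary point sets we take

$$
k=\Big\lfloor\frac{\log\log n}{2e}\Big\rfloor,\qquad \sigma=1,\qquad \rho=\lceil1+2e\log k\rceil . \tag{5}
$$

The bit-reversal sequence produces very few types, so only the batch size limits $k$. With $h=\log n$, we then take

$$
\rho=\lceil(\log h)^{1/3}\rceil,\qquad k=\lfloor h^{1/4}2^{-\rho^2}\rfloor,\qquad \sigma=\Big\lceil\frac{1+2\log k}{\rho}\Big\rceil . \tag{6}
$$

Both choices assume that $n$ is sufficiently large. The constants are enormous, and we do not claim a speedup at practical sizes.

## IV. Comparisons with Previous Methods

Table I gives the cost per point or per operation for arbitrary weights. The previous upper bounds are those of the binary procedure and its online counterpart, the balanced tree.

**Table I.** Number of additions and subtractions, divided by $n$.

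| Problem and model | Lower bound | Previous upper bound | BDS |
|---|---|---|---|
| Partial sums, online group | $\Omega(\log n)$ [2] | $O(\log n)$ | not applicable |
| Partial sums, offline semigroup | $\Omega(\log n)$ [3] | $O(\log n)$ | not applicable |
| Partial sums, offline group | $\Omega(\log\log n)$ [4] | $O(\log n)$ | $\log n/(\log\log n)^{1-o(1)}$ |
| Boxes in $\mathbb R^d$, offline group | $\Omega(\log\log n)$ [4] | $O(\log^{d-1}n)$ | $\log^{d-1}n/(\log\log n)^{d-1-o(1)}$ |
| Bit reversal, offline group | | $O(\log n)$ | $(\log n)^{3/4+o(1)}$ |

## V. Theoretical Properties

We first state the batch theorem used in Algorithm 1. Here $I_J\otimes A$ is the direct sum of $J$ copies of $A$.

**Theorem 1.** *Let $\rho\ge2$, $\sigma\ge1$ and $D\ge1$ be integers, and define $t$ and $\Lambda$ by (4). There is a positive integer $J=J(\rho,\sigma,D)$ with*

$$
\log J=O\big(2^{\rho^2}t^2+t\log(2D)\big)
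$$

*and the following property. If a zero-one matrix $A$ has at most $D$ rows and $D$ columns, and at most $t/2$ ones in each row and column, then*

$$
L(I_J\otimes A)=O(\Lambda JD).
$$

*The implied constants are absolute.*

This gives the cost of BDS for any admissible parameters.

**Proposition 1.** *Suppose that $t\ge2g^2$ and that at most $\Theta$ types occur in each pass. Put $J^*=\max_{D\le B}J(\rho,\sigma,D)$. For fixed $d$, Algorithm 1 computes (1) with*

$$
O\big(\Lambda\,\ell^{\,e}\,(n+\Theta J^*B)\big)
$$

*additions and subtractions.*

With the parameters (5), the padding term is negligible, and we obtain the main result.

**Theorem 2.** *Fix $d\ge2$. For any $n$ points in $\mathbb R^d$ with weights in any abelian group, the sums (1) can be computed with*

$$
O\!\left(n\Big(\frac{\log n}{\log\log n}\Big)^{d-1}(\log\log\log n)^6\right)
$$

*additions and subtractions. Given the ranks of the coordinates, the same bound holds for deterministic time on a word RAM with unit-cost group operations.*

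For observations $(X_i,Y_i)$ with real weights $w_i$, the weighted Kendall's tau is

$$
\tau_w=\frac{\sum_{i\ne j}w_iw_j\,\mathrm{sign}(X_i-X_j)\,\mathrm{sign}(Y_i-Y_j)}{\sum_{i\ne j}w_iw_j},
$$

provided that the denominator is nonzero.

**Corollary 1.**

*(a) The bound of Theorem 2 holds for summing $n$ weighted points over each of $n$ axis-parallel boxes in $\mathbb R^d$, with ties allowed.*

*(b) Any offline sequence of $n$ partial-sums operations can be answered with $o(n\log n)$ group operations, namely the bound of Theorem 2 for $d=2$.*

*(c) Given the ranks of untied observations, $\tau_w$ can be computed within the same bound, together with $O(n)$ multiplications and one division.*

Finally, let $n=2^h$ and let $\mathrm{rev}(i)$ reverse the $h$ bits of $i$. At time $i=0,\dots,n-1$, the bit-reversal sequence asks for the sum of the entries below position $\mathrm{rev}(i)$ and then updates that position. This is the standard hard input for the online problem [13]. It corresponds to (1) for the points $(\mathrm{rev}(i),i)$.

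**Theorem 3.** *Over any abelian group, the bit-reversal sequence can be answered offline with*

$$
n(\log n)^{3/4}\,2^{O((\log\log n)^{2/3})}
$$

*additions and subtractions.*

In other words, this input cannot even yield a lower bound of $(\log n)^{3/4+\varepsilon}$ per operation in the offline group model, for any $\varepsilon>0$.

## VI. Concluding Remarks

We have shown that offline partial sums do not require $\Omega(\log n)$ group operations each. The saving needs both subtraction and advance knowledge of the operations.

We have not determined the exact complexity. In the plane it lies between $\Omega(n\log\log n)$ and $n\log n/(\log\log n)^{1-o(1)}$. For arbitrary point sets, our method is limited by the number of types: blocks of more than polylogarithmic size need not repeat. Theorem 3 shows that the saving grows to a power of $\log n$ when they do. Whether such a saving is possible for every point set remains open.

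## Appendix: Proofs

We identify a permutation $\pi$ of a finite set with the matrix sending the basis vector indexed by $y$ to the one indexed by $\pi y$. Products are applied from right to left.

Theorem 1 is proved in four steps. Lemma 1 sets up a grid. Lemma 2 uses the grid to turn one cheap sum of permutations into many copies of another. We apply it first to a convolution, in Lemma 3, and then to the matrix that Lemma 3 produces.

### A. Selectors

Put

$$
a=\rho\sigma,\qquad \omega=\rho2^\sigma,\qquad N=\sigma\rho\omega,\qquad H=(\rho\omega)^2 .
$$

Then $t=2^a$, $a\le N\le H$ and $\Lambda=a^2H$.

Consider a grid with $\rho$ rows and $\omega$ *cells* per row, where each cell is an ordered set of $\sigma$ elements. A *word* is a subset of these $N$ elements. A *selector* is a union of $\rho$ cells, one from each row, so it has $a$ elements.

Let $\mathcal V=\mathbb F_2^a$, and write $|V|$ for the Hamming weight of $V\in\mathcal V$. For a word $v$ and a selector $U$, let $v[U]\in\mathcal V$ be the indicator vector of $v\cap U$, read row by row. Put $v[\emptyset]=0$.

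**Lemma 1.** *There are sets $U_\alpha$, $\alpha\in\mathcal V$, each a selector or empty, and a set $\mathcal S$ of pairs $(u,\alpha)$ with the following properties.*

1. *For $(u,\alpha)\in\mathcal S$, the set $U_\alpha$ is a selector disjoint from the word $u$.*
2. *$|\mathcal S|\ge 2^N/(24(a+1))$.*
3. *If $(u,\alpha),(u',\alpha')\in\mathcal S$ and $\beta\in\mathcal V$ satisfy $u\subseteq u'\cup U_{\alpha'}\subseteq u\cup U_\beta$, then $(u,\alpha)=(u',\alpha')$ and $\beta=\alpha$.*

*Proof.* Declare $m=\lceil t/12\rceil$ indices active and give them independent uniform selectors. The other indices receive the empty set.

For active $\alpha$ and a word $u$ disjoint from $U_\alpha$, call $(u,\alpha)$ *isolated* if every other active $\beta$ satisfies

$$
U_\beta\cap u\ne\emptyset\qquad\text{and}\qquad U_\beta\not\subseteq u\cup U_\alpha .
$$

Given the selectors, choose $u$ uniformly among the $2^N/t$ words disjoint from $U_\alpha$. Each of the two conditions fails with probability $2^{|U_\alpha\cap U_\beta|}/t$. Averaging over the selectors gives

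$$
\mathbb E\,2^{|U_\alpha\cap U_\beta|}=\Big(1+\frac{2^\sigma-1}{\omega}\Big)^\rho<3 .
$$

Thus $(u,\alpha)$ is isolated with probability at least $1-6(m-1)/t\ge1/2$. Some choice of selectors therefore has at least $m2^N/(2t)\ge2^N/24$ isolated pairs. Let $\mathcal S$ consist of those for which $|u|$ has the most frequent residue modulo $a+1$. This gives properties 1 and 2.

For property 3, put $T=(u'\cup U_{\alpha'})\setminus u$. Then $T\subseteq U_\beta$, so $0\le|T|\le a$. Also $|T|=|u'|+a-|u|\equiv a\pmod{a+1}$. Hence $|T|=a$ and $T=U_\beta$, so $\beta$ is active.

Since $U_\beta$ is disjoint from $u$, the isolation of $(u,\alpha)$ gives $\beta=\alpha$. Since $U_\beta\subseteq u'\cup U_{\alpha'}$, the isolation of $(u',\alpha')$ gives $\beta=\alpha'$. Finally $u\cup U_\alpha=u'\cup U_\alpha$, and both unions are disjoint, so $u=u'$. ∎

Fix this choice from now on. Taking $\beta=\alpha'$ in property 3 shows that distinct pairs have distinct *sources* $u$. Taking $\beta=\alpha$ shows that they have distinct *targets* $u\cup U_\alpha$.

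### B. Extracting Sums of Permutations

**Lemma 2.** *Let $X$ and $Y$ be finite sets, and let*

$$
C=c\sum_{\alpha\in\mathcal V}\varepsilon_\alpha\pi_\alpha ,
$$

*where $c\in\mathbb Z$, $\varepsilon_\alpha=\pm1$, and each $\pi_\alpha$ is a permutation of $Y$. Suppose that permutations $\Phi(v,y)$, $\Psi(v,y)$ and $R_{\alpha,y}(V)$ of $X$ satisfy*

$$
\Psi(v,\pi_\alpha y)\,\Phi(v,y)=R_{\alpha,y}(v[U_\alpha]) \tag{7}
$$

*for all words $v$, all $y\in Y$ and all $\alpha\in\mathcal V$. Then the matrix*

$$
G=\bigoplus_{(u,\alpha)\in\mathcal S}\ \bigoplus_{y\in Y}\ c\,\varepsilon_\alpha\sum_{V\in\mathcal V}(-1)^{a-|V|}R_{\alpha,y}(V)
$$

*satisfies*

$$
L(G)\le24(a+1)\,|\mathcal S|\,|X|\,\big(L(C)+N|Y|\big).
$$

*Proof.* Let $Z$ be the subset-sum matrix on words, with $Z[v,u]=1$ if $u\subseteq v$ and $0$ otherwise. Its inverse has entry $(-1)^{|v'\setminus v|}$ at $(v',v)$ if $v\subseteq v'$, and $0$ otherwise. Processing one grid element at a time applies either matrix in $N2^{N-1}$ steps.

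On arrays indexed by triples $(v,y,x)$, consider

$$
K=Z^{-1}\,\Psi\,C\,\Phi\,Z .
$$

Here $Z$ acts on the first index and $C$ on the second. The factor $\Phi$ is the permutation $(v,y,x)\mapsto(v,y,\Phi(v,y)x)$, and similarly for $\Psi$. Permutations cost nothing, so

$$
L(K)\le2^N|X|\,\big(L(C)+N|Y|\big).
$$

By (7), the block of $K$ from the word $u$ to the word $v'$ sends the basis vector $(y,x)$ to

$$
c\sum_{\beta\in\mathcal V}\varepsilon_\beta\sum_{v:\;u\subseteq v\subseteq v'}(-1)^{|v'\setminus v|}\,\big(\pi_\beta y,\ R_{\beta,y}(v[U_\beta])\,x\big). \tag{8}
$$

The inner sum is empty unless $u\subseteq v'$. If $v'\setminus u$ contains an element outside $U_\beta$, toggling that element in $v$ reverses the sign and preserves $v[U_\beta]$. The inner sum therefore vanishes unless $u\subseteq v'\subseteq u\cup U_\beta$.

Keep only the columns whose word is a source and the rows whose word is a target. By property 3 of Lemma 1, a nonzero block joins the source and target of a single pair $(u,\alpha)$, and only $\beta=\alpha$ contributes to it.

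In that block, $V=v[U_\alpha]$ runs once through $\mathcal V$, and the sign in (8) is $(-1)^{a-|V|}$. Renaming the row index $\pi_\alpha y$ as $y$ shows that the submatrix is $G$. Property 2 of Lemma 1 now gives the bound. ∎

### C. A Cheap Sum Whose Terms Can Be Told Apart

Let $\mathcal E$ be the set of unordered pairs of cells in different rows, and put $E=|\mathcal E|\le H$. Write $\mathbf e_V$, $V\in\mathcal V$, for the standard basis of $\mathbb F_2^{\mathcal V}$.

**Lemma 3.** *For each $q\in\{2,3\}$, there are a finite set $Y$, permutations $\pi_V$ of $Y$ for $V\in\mathcal V$, and maps $\kappa,\kappa':Y\to\mathbb F_2^{\mathcal V}$ such that*

$$
\kappa'(\pi_Vy)=\kappa(y)+\mathbf e_V\qquad\text{for all }y\text{ and }V. \tag{9}
$$

*Moreover, $\log|Y|=O(2^{\rho^2}t^2)$, and the matrix*

$$
C=q^E\sum_{V\in\mathcal V}(-1)^{a-|V|}\pi_V
$$

*satisfies $L(C)=O(aH|Y|)$.*

*Proof.* **Step 1: a convolution.** Let $Y_0=(\mathbb Z/q)^{\mathcal E}$. Let $\mathcal E_\alpha\subseteq\mathcal E$ be the set of pairs with both cells in $U_\alpha$, and let $h_\alpha\in Y_0$ be its indicator vector. Define $C_0$ to be $q^E$ times the sum, over $\alpha\in\mathcal V$, of the translations $z\mapsto z+h_\alpha$.

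Let $\zeta$ be a primitive $q$th root of unity, and put

$$
F[\xi,z]=\zeta^{\langle\xi,z\rangle},\qquad F^*[z,\xi]=\zeta^{-\langle\xi,z\rangle},\qquad \Delta=\mathrm{diag}\Big(\sum_\alpha\zeta^{\langle\xi,h_\alpha\rangle}\Big)_{\xi\in Y_0}.
$$

Orthogonality of characters gives $C_0=F^*\Delta F$.

The ring $\mathbb Z[\zeta]$ has the $\mathbb Z$-basis $\{1\}$ or $\{1,\zeta\}$. We carry out the product coefficientwise in this basis and read off the coefficient of $1$. Each of $F$ and $F^*$ is a Kronecker product of $E$ matrices of order $q$, and costs $O(E)$ steps per entry. Each entry of $\Delta$ acts as an integer matrix of order at most two with entries $O(t)$, and costs $O(a)$ steps. Hence $L(C_0)=O(H|Y_0|)$.

**Step 2: registers.** A *register* holds a pair $(s,\lambda)\in\mathcal V\times\mathbb F_2^{\mathcal V}$. The group $\mathcal V$ acts on its contents in two ways:

$$
f_W(s,\lambda)=(s+W,\lambda),\qquad f'_W(s,\lambda)=(s+W,\ \lambda+\mathbf e_s+\mathbf e_{s+W}).
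$$

Each family consists of commuting permutations whose squares are the identity. Also,

$$
f'_Vf_V(s,\lambda)=(s,\ \lambda+\mathbf e_s+\mathbf e_{s+V}). \tag{10}
$$

Take one register for each pair $(\alpha,p)$ with $U_\alpha\ne\emptyset$ and $p\in(\mathbb Z/q)^{\mathcal E_\alpha}$. Let $X$ be the set of joint contents of all registers. There are at most $t\,3^{\rho^2/2}\le t\,2^{\rho^2}$ registers, so $\log|X|=O(2^{\rho^2}t^2)$.

Fix $z\in Y_0$, a register $(\alpha,p)$ and a cell $\gamma$ of $U_\alpha$.

- Call $\gamma$ *early* for this register if $z_{\{\gamma,\gamma'\}}=p_{\{\gamma,\gamma'\}}$ for every other cell $\gamma'$ of $U_\alpha$.
- Call $\gamma$ *late* if $z_{\{\gamma,\gamma'\}}=p_{\{\gamma,\gamma'\}}+1$ for every such $\gamma'$.

Since $\rho\ge2$, no cell is both early and late. A register also cannot have an early cell $\gamma$ and a different late cell $\gamma'$, because the two conditions conflict at $\{\gamma,\gamma'\}$.

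For a cell $\gamma$ and a word $v$, define a permutation $\phi_\gamma(v,z)$ of $X$ as follows. On a register $(\alpha,p)$ with $\gamma\subseteq U_\alpha$, put $W=(v\cap\gamma)[U_\alpha]$. Act by $f_W$ if $\gamma$ is early and by $f'_W$ if $\gamma$ is late. In all other cases, act trivially.

For fixed $z$, each register uses at most one of the two actions. The permutations $\phi_\gamma(v,z)$ therefore commute, and each has square one. Set

$$
\Phi(v,z)=\Psi(v,z)=\prod_\gamma\phi_\gamma(v,z).
$$

**Step 3: cancellation.** The permutation $\phi_\gamma(v,z)$ depends only on $v\cap\gamma$ and on the coordinates of $z$ at pairs containing $\gamma$. If $\gamma\not\subseteq U_\alpha$, then $h_\alpha$ vanishes at all those pairs, so $\phi_\gamma(v,z+h_\alpha)=\phi_\gamma(v,z)$.

Move these factors to the right in $\Psi(v,z+h_\alpha)$ and to the left in $\Phi(v,z)$. They cancel, leaving

$$
\Psi(v,z+h_\alpha)\,\Phi(v,z)=\prod_{\gamma\subseteq U_\alpha}\phi_\gamma(v,z+h_\alpha)\ \prod_{\gamma\subseteq U_\alpha}\phi_\gamma(v,z).
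$$

The right side depends on $v$ only through $V=v[U_\alpha]$. Call it $R_{\alpha,z}(V)$, taking the identity when $U_\alpha$ is empty. Thus (7) holds.

For nonempty $U_\alpha$, consider the register $(\alpha,z|_{\mathcal E_\alpha})$. All cells of $U_\alpha$ are early for it at $z$ and late at $z+h_\alpha$. Hence $R_{\alpha,z}(V)$ acts on this register by (10).

**Step 4: the resulting sum.** Let $Y=\mathcal S\times Y_0\times X$ and define

$$
\pi_V\big((u,\alpha),z,x\big)=\big((u,\alpha),z,R_{\alpha,z}(V)x\big).
$$

Lemma 2, applied to $C_0$, produces exactly the matrix $C$ in the statement. Its cost is

$$
O\big(a|\mathcal S||X|(H+N)|Y_0|\big)=O(aH|Y|).
$$

Since $H=\rho^44^\sigma=O(2^{\rho^2}t^2)$, we also have $\log|Y|\le N+2E+\log|X|=O(2^{\rho^2}t^2)$.

For $y=((u,\alpha),z,x)$, let $(s,\lambda)$ be the content of register $(\alpha,z|_{\mathcal E_\alpha})$ in $x$. Define

$$
\kappa(y)_W=\lambda_{s+W}\quad(W\in\mathcal V),\qquad \kappa'(y)=\kappa(y)+\mathbf e_0 .
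$$

By (10), $\kappa(\pi_Vy)=\kappa(y)+\mathbf e_0+\mathbf e_V$, which gives (9). ∎

### D. Proof of Theorem 1

Pad $A$ with zeros to order $D$. By König's edge-coloring theorem, $A$ is a sum of $t/2$ zero-one matrices, each with at most one $1$ in every row and column. Index these as $A_V$ by the $t/2$ vectors $V\in\mathcal V$ for which $a-|V|$ is even. Put $A_V=0$ for the other vectors.

Let $T_V$ be the permutation of $[D]\times\{0,1\}$ that exchanges $(j,0)$ and $(i,1)$ whenever $A_V[i,j]=1$, and fixes all other elements. Then $T_V^2$ is the identity. The block of

$$
T=\sum_{V\in\mathcal V}(-1)^{a-|V|}T_V
$$

with rows $[D]\times\{1\}$ and columns $[D]\times\{0\}$ is $A$.

Fix $q\in\{2,3\}$ and take $Y,\pi_V,\kappa,\kappa',C$ from Lemma 3. Now let $X=([D]\times\{0,1\})^{\mathcal V}$, and write $T_V^{(\beta)}$ for $T_V$ acting on coordinate $\beta$ of $X$. Define

$$
\Phi(v,y)=\prod_{\beta\in\mathcal V}\big(T^{(\beta)}_{v[U_\beta]}\big)^{\kappa(y)_\beta},\qquad
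\Psi(v,y)=\prod_{\beta\in\mathcal V}\big(T^{(\beta)}_{v[U_\beta]}\big)^{\kappa'(y)_\beta}.
$$

Factors with different $\beta$ act on different coordinates, and every factor has square one. So (9) gives

$$
\Psi(v,\pi_\alpha y)\,\Phi(v,y)=T^{(\alpha)}_{v[U_\alpha]} .
$$

Apply Lemma 2 with $R_{\alpha,y}(V)=T_V^{(\alpha)}$. Up to reordering, the resulting matrix is a direct sum of

$$
J_q=|\mathcal S|\,|Y|\,(2D)^{t-1}
$$

copies of $\pm q^ET$. Its cost is

$$
O\big(a|\mathcal S||X|(aH+N)|Y|\big)=O(\Lambda J_qD).
$$

Restrict each copy to the block $A$, and correct the signs with at most one subtraction per output. This gives

$$
L(I_{J_q}\otimes q^EA)=O(\Lambda J_qD).
$$

Put $J=J_2J_3$. This number does not depend on $A$, and $\log J=O(2^{\rho^2}t^2+t\log(2D))$. Repeating the two programs computes both $I_J\otimes2^EA$ and $I_J\otimes3^EA$ in $O(\Lambda JD)$ steps.

Finally, choose integers $b_2,b_3$ of absolute value at most $3^E$ with $b_22^E+b_33^E=1$. Forming this combination of the two results costs $O(E)=O(\Lambda)$ steps per output, and yields $I_J\otimes A$. ∎

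### E. Proof of Proposition 1

Correctness was shown in Section II-A. Steps 2 and 5 of Algorithm 1 use $O(dn)$ additions per pass.

Since $g^2\le t/2$, Theorem 1 applies to $N_\theta$, $S_\theta$ and $Q_\theta$. Together with $L(P_\theta)\le D$ and (3), it gives $L(I_J\otimes M_\theta)=O(\Lambda JD)$.

The blocks of a pass have total length $n$, and padding adds at most $\Theta J^*B$. There are $\ell^e$ passes. ∎

### F. Proof of Theorem 2

Use the parameters (5). Then $2g^2\le t\le4g^2$ and $\rho=O(\log\log\log n)$, so $\Lambda=O((\log\log\log n)^6)$.

We have $B\le\sqrt{\log n}$. The number of possible types is therefore at most $(B+1)^B=n^{o(1)}$. By Theorem 1,

$$
\log J^*\le2^{O((\log\log\log n)^2)}=o(\log n).
$$

Thus $\Theta J^*B=n^{o(1)}$. Since $\ell=O(\log n/\log\log n)$, Proposition 1 gives the bound. The running time was established in Section III-A. ∎

### G. Proof of Corollary 1

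(a) By inclusion and exclusion, a box sum is a signed sum of $2^d$ orthant sums. Add their corners as points of weight zero and replace each coordinate by its rank. In a tie, place a corner before the data points if its inequality is strict, and after them otherwise. Theorem 2 then applies to these $O(n)$ points.

(b) A prefix query sums the updates in a quadrant of the (position, time) plane, so this is a case of (a).

(c) As in [7], we have $\tau_w=1-4s_w/\sum_{i\ne j}w_iw_j$, where

$$
s_w=\sum_iw_i\sum_{j:\;X_j<X_i,\;Y_j>Y_i}w_j .
$$

The inner sums are (1) for the points $(X_i,-Y_i)$. The denominator equals $(\sum_iw_i)^2-\sum_iw_i^2$. ∎

### H. Proof of Theorem 3

Use the parameters (6), with $e=1$, $g=k$ and $B=2^k$.

In a given pass, a list consists of all times $i$ whose lowest $f$ bits are prescribed, where $f$ depends only on the pass. In order, these times are $i_0+2^fj$ for $0\le j<2^{h-f}$. The label is a function of $j\bmod2^k$, and this function is the same for every list of the pass. Also $h-f\ge k$, so all blocks are full. Each pass therefore has a single type, and $\Theta=1$.

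The choice of $\sigma$ gives $2k^2\le t\le2^{\rho+1}k^2$. By Theorem 1,

$$
\log J^*=O\big(2^{\rho^2+2\rho}k^4\big)=O\big(h\,2^{-3\rho^2+2\rho}\big)=o(h).
$$

Since also $k=o(h)$, we get $J^*B=n^{o(1)}$.

Both $\sigma$ and $\rho^2$ are $O((\log h)^{2/3})$. Hence

$$
\Lambda=2^{O((\log h)^{2/3})},\qquad \ell=h^{3/4}\,2^{O((\log h)^{2/3})}.
$$

Proposition 1 completes the proof. ∎
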